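\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[Cantor spectrum and localization along iets]{Cantor Spectrum and Localization for Operators Along Interval Exchange Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Schr\"odinger operator whose potential codes an infinite orbit of an arbitrary interval exchange transformation has Cantor spectrum of measure zero. This spectrum need not be singular continuous: for each $m\ge1$ we construct a minimal interval exchange, with exactly $m$ ergodic measures, along which all the operators have pure point spectrum at large coupling. This settles a question of Cobo, Gutierrez and de Oliveira. The examples include a primitive substitution and codings of all badly approximable rotations.
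\end{abstract}

\maketitle

\section{Introduction and Main Results}

Cobo, Gutierrez and de Oliveira \cite{CGO} studied the operators
\begin{equation}\label{ham}
(H_\omega\psi)(j)=\psi(j+1)+\psi(j-1)+\omega_j\psi(j),\qquad \psi\in l^2(\Z),
\end{equation}
with a potential $\omega$ that codes an orbit of an interval exchange transformation (iet). They proved that, for almost every iet and almost every orbit, the spectrum is a Cantor set of zero Lebesgue measure and is purely singular continuous. They asked whether this description remains valid for minimal iets with several ergodic measures.

Here we answer both halves of that question. The statement about the spectrum as a set holds for every iet and every infinite orbit. The statement about the spectral type fails in general, with any prescribed number of ergodic measures, and it can fail for all orbits at once.

\medskip
\noindent{\bf Interval exchanges.} Let $\lambda\in\R^n_+$ have sum one, and divide $[0,1)$ into consecutive intervals $I_1,\dots,I_n$ of lengths $\lambda_1,\dots,\lambda_n$, closed on the left and open on the right. Given a permutation $\pi$, the iet $T=(\pi,\lambda)$ translates $I_i$ to the position $\pi(i)$. It is {\it minimal} if all its orbits are dense, and then $\pi$ is irreducible. The {\it itinerary} $\omega_\lambda(x)\in\{1,\dots,n\}^\Z$ has $j$-th entry $i$ when $T^jx\in I_i$. The closure of the set of itineraries is a subshift $\Omega_\lambda$. A map $V:\{1,\dots,n\}\to\R$ turns $\omega\in\Omega_\lambda$ into the potential $V(\omega)=(V(\omega_j))_{j\in\Z}$.

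\begin{Theorem}\label{thmZero}
Let $T$ be any iet and let $V$ be injective. For every $x$ with infinite orbit, the spectrum of $H_{V(\omega_\lambda(x))}$ is a Cantor set of zero Lebesgue measure.
\end{Theorem}

The orbit has to be infinite, since periodic potentials have band spectrum. Theorem~\ref{thmZero} is a case of Theorem~\ref{thmSub} below, which concerns general subshifts of low complexity.

Recall that $\alpha$ is {\it badly approximable} if $\inf_{j\ge1}j\|j\alpha\|>0$, where $\|\cdot\|$ is the distance to $\Z$.

\begin{Theorem}\label{thmLoc}
Let $m\ge1$ and $0<\gamma<1$. There are a minimal iet with exactly $m$ ergodic probability measures, and constants $C,c>0$, with the following property. If $V(i+1)-V(i)\ge100$ for $1\le i<n$, then for every $\omega\in\Omega_\lambda$ the operator $H_{V(\omega)}$ has an orthonormal basis of eigenvectors $(\psi_l)_{l\in\Z}$ such that
\[
|\psi_l(j)|\le C\,e^{-c|j-l|^\gamma},\qquad j,l\in\Z .
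\]
For $m=1$ the iet can be taken to be the rotation by any given badly approximable number, with the circle cut into $n$ intervals.
\end{Theorem}

\begin{Corollary}\label{corRot}
Let $\alpha$ be irrational, and consider the potentials $(f(x+j\alpha))_{j\in\Z}$, where $f$ is a step function on $\R/\Z$. If $\alpha$ is badly approximable, there is an $f$ for which the spectrum is pure point for every $x$. Otherwise, for every $f$, there are no eigenvalues for almost every $x$.
\end{Corollary}

The second half of this corollary is the classical argument of \cite{DP}.

\begin{Corollary}\label{corSub}
There are a primitive substitution and a real function $V$ on its alphabet such that, for every $\omega$ in the substitution subshift, $H_{V(\omega)}$ has pure point spectrum, and the spectrum is a Cantor set of measure zero.
\end{Corollary}

In this last example the transfer matrices grow subexponentially at every energy in the spectrum \cite{DL}, so Theorem~\ref{thmLoc} cannot hold there with $\gamma=1$.

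The zero measure statement in \cite{CGO} comes from the theorem of Damanik and Lenz \cite{DL}. That theorem assumes Boshernitzan's condition (B), which forces unique ergodicity. Some Toeplitz subshifts without (B) are treated in \cite{LQ}. For a class of iets, Avila, Damanik and Zhang \cite{ADZ} proved the weaker property that the density of states is singular. Zhang \cite{Zh} showed that, for any minimal aperiodic subshift, the measure of the spectrum tends to zero as the coupling grows. Continuous sampling functions over iets are studied in \cite{CDK}.

As for the spectral type, the known results for minimal codings exclude eigenvalues. There are none for Sturmian potentials \cite{DKL}. Hetzel and Pavlov \cite{HP} recently proved that there are almost surely none for two-interval codings of rotations, apart from countably many undecided cases. An eigenvalue for a non-minimal substitution system appears in \cite{EG}. We know of no earlier example of an eigenvalue for the coding of a minimal iet or for a primitive substitution.

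Our potentials are monotone in the phase. The idea of combining monotonicity with the finite rank of the single downward jump is due to Jitomirskaya and Kachkovskiy \cite{JK}. They need a lower bound on the slope, and \cite{KKPS} allows some flat pieces. Here the slope vanishes everywhere outside a finite set.

One question is left open. The iets of Theorem~\ref{thmLoc} have pairs of endpoints on a common orbit, and some of their endpoints are not discontinuities of $T$. We do not know whether eigenvalues can occur under Keane's condition (the orbits of the interior endpoints are infinite and disjoint) when $V$ depends on one letter. They do occur when $V$ depends on two consecutive letters; see the end of Section~\ref{secEx}.

\section{Some related results}

In this section we list the results that we quote, and reduce Theorem~\ref{thmZero} to a statement about subshifts.

Let $\Omega$ be a minimal subshift over a finite set of real numbers, and let $p(\ell)$ be the number of its words of length $\ell$. The spectrum $\Sigma$ of $H_\omega$ is the same for all $\omega\in\Omega$, and it has no isolated points \cite{Pa}. For a word $w=w_1\dots w_\ell$ and an invariant probability measure $\mu$, put
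\[
M_E(w)=\begin{pmatrix}E-w_\ell&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-w_1&-1\\1&0\end{pmatrix},
\]
\[
L_\mu(E)=\lim_{\ell\to\infty}\frac1\ell\int\log\|M_E(\omega_1\dots\omega_\ell)\|\,d\mu(\omega).
\]

\begin{Theorem}[\cite{Jo}]\label{thmJo}
If there is $c>0$ such that $\|M_E(w)\|\ge ce^{c|w|}$ for all words $w$ of $\Omega$, then $E\notin\Sigma$.
\end{Theorem}

\begin{Theorem}[\cite{Ko}]\label{thmKo}
If $\Omega$ is aperiodic and $\mu$ is ergodic, then $L_\mu(E)>0$ for Lebesgue almost every $E$.
\end{Theorem}

\begin{Theorem}[\cite{DP}]\label{thmDP}
If for infinitely many $q\ge1$ one has $\omega_{j-q}=\omega_j=\omega_{j+q}$ for all $1\le j\le q$, then $H_\omega$ has no eigenvalues.
\end{Theorem}

We also use three standard facts.
\begin{itemize}
\item[(F1)] The domain of an iet is a finite disjoint union of invariant sets, each a finite union of half-open intervals, on each of which either all orbits are periodic or all orbits are dense \cite[\S14.5]{KH}.
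\item[(F2)] If an iet is minimal, so is $\Omega_\lambda$ \cite{Ke}.
\item[(F3)] A minimal subshift with $p(\ell)=O(\ell)$ has finitely many ergodic measures \cite{Bo}.
\end{itemize}

The following result is proved in the next section.

\begin{Theorem}\label{thmSub}
Let $\Omega$ be a minimal aperiodic subshift with at most countably many ergodic measures. If $\sum_\ell \ell^{-2}\log p(\ell)<\infty$, then $\Sigma$ is a Cantor set of zero Lebesgue measure.
\end{Theorem}

The hypothesis on the ergodic measures cannot be dropped: Zhang \cite{Zh}, refining \cite{ADZ}, found minimal aperiodic subshifts with $p(\ell)=O(\ell^{1+\epsilon})$ and spectrum of positive measure.

To deduce Theorem~\ref{thmZero}, let $\Omega$ be the orbit closure of $V(\omega_\lambda(x))$. By (F1), $x$ lies in an invariant finite union of intervals on which $T$ acts as a minimal iet. The subshift $\Omega$ is a factor of the coding of that iet, so it is minimal by (F2). If the itinerary of $x$ had period $q$, then $T^{jq}x-x=j(T^qx-x)$ for all $j$, which forces $T^qx=x$. Hence $\Omega$ is aperiodic. Finally $p(\ell)\le(n-1)\ell+1$, so (F3) and Theorem~\ref{thmSub} apply.

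\section{Proof of Theorem~\ref{thmSub}}

As in \cite{ADZ}, we discard energies by counting words. We then show that $\log\|M_E\|$ is almost additive at the remaining energies.

For a word $w$, let $H_w$ be the operator \eqref{ham} on $\{1,\dots,|w|\}$ with potential $w$. The energies within $1/(\ell^3p(\ell))$ of an eigenvalue of some $H_w$ with $|w|=\ell$ form a set of measure at most $2/\ell^2$. By the Borel--Cantelli lemma, for almost every $E$ there is $C\ge1$ with
\begin{equation}\label{nonres}
\|(H_w-E)^{-1}\|\le R(\ell):=C\ell^3p(\ell)\qquad\text{whenever }|w|\le\ell .
\end{equation}
By Theorem~\ref{thmKo}, almost every $E$ also satisfies $L_\mu(E)>0$ for all the countably many ergodic $\mu$. Fix $E$ with both properties. It is enough to prove that $E\notin\Sigma$.

Put $P(w)=\det(E-H_w)$ and $a(w)=\log\|M_E(w)\|$. One entry of $M_E(w)$ is $P(w)$. The other nonzero entries are, up to sign, the determinants obtained by deleting the first letter, the last letter, or both. By Cramer's rule and \eqref{nonres},
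\[
|P(w)|\le\|M_E(w)\|\le2R(|w|)^2|P(w)|.
\]
The matrix $H_{ww'}-H_w\oplus H_{w'}$ has rank two and norm one. So the ratio $|P(ww')|/|P(w)P(w')|$ and its inverse are both at most $(1+R(|ww'|))^2$. Consequently
\begin{equation}\label{almostadd}
|a(ww')-a(w)-a(w')|\le e(|ww'|),\qquad e(\ell):=6\log R(\ell)+3 .
\end{equation}
The function $e$ is increasing, and the hypothesis on $p$ gives
\[
r_k:=2\sum_{i>k}2^{-i}e(2^i)\longrightarrow0\qquad(k\to\infty).
\]

Let $N=2^k$. Cut a word whose length $\ell$ is a multiple of $N$ into blocks of length $N$, and rebuild it by merging neighbours in pairs. At stage $i>k$ there are at most $\ell/2^{i-1}$ mergers, each producing a word of length at most $2^i$. By \eqref{almostadd}, the value of $a$ on the word differs from its sum over the blocks by at most $\ell r_k$. Deleting a letter at either end of a word changes $a$ by a bounded amount. Averaging over the $N$ possible positions of the grid of blocks, we obtain, for all $\omega\in\Omega$ and all $\ell$,
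\begin{equation}\label{birk}
\Big|a(\omega_1\dots\omega_\ell)-\sum_{j=0}^{\ell-1}f_k(S^j\omega)\Big|\le\ell r_k+C'N .
\end{equation}
Here $S$ is the shift and $f_k(\omega)=a(\omega_1\dots\omega_N)/N$.

It follows that $|L_\mu(E)-\int f_k\,d\mu|\le r_k$ for every invariant $\mu$. Thus $\mu\mapsto L_\mu(E)$ is continuous and affine on the compact convex set of invariant probability measures. Its minimum $c$ is attained at an ergodic measure, so $c>0$. Take $k$ with $r_k<c/4$. Then $\int f_k\,d\mu\ge3c/4$ for every invariant $\mu$, and so all sufficiently long Birkhoff averages of the continuous function $f_k$ exceed $c/2$, uniformly on $\Omega$. By \eqref{birk}, $a(w)\ge c|w|/4-C'N$ for all long words $w$. Theorem~\ref{thmJo} gives $E\notin\Sigma$. \qed

\section{Cyclic extensions of rotations}\label{secEx}

We now construct the iets of Theorem~\ref{thmLoc}. Fix $\alpha\in(0,1)$ and $0<c_0\le1$ with
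\begin{equation}\label{bad}
\|j\alpha\|\ge c_0/|j|\qquad(j\ne0).
\end{equation}
Then
\begin{equation}\label{gaps}
\begin{gathered}
\text{any $M$ consecutive multiples of $\alpha$ meet}\\
\text{every half-open arc of $\R/\Z$ of length $3/(c_0M)$.}
\end{gathered}
\end{equation}
Indeed, there is a reduced fraction $a/q$ with $q\le M$ and $|q\alpha-a|<1/M$, and \eqref{bad} gives $q>c_0M$. For $0\le j<q$ the point $j\alpha$ is within $1/M$ of $ja/q$, so the gaps are at most $1/q+2/M$.

\medskip
\noindent{\bf The constants.} For an even integer $K\ge12$ and $k\ge0$, put
\[
\eta_k=\frac{c_0}{5K^{k+3}},\qquad D_k=(K/4)^{\max(k,1)},\qquad \epsilon_k=\sinh^{-2}(D_k/2).
\]
Fix $K$ so large that
\begin{equation}\label{Klarge}
K/4\ge K^\gamma,\qquad\sum_{k\ge0}(4K^{k+2}+1)\sqrt{8\epsilon_k}\le\frac1{10}.
\end{equation}
Take an integer $d$ with $d^2\ge15K^3/c_0^2$, and let
\[
\B_0=\Big\{\frac{a+\frac12+b\alpha}{d}:\ a\in\Z,\ 1\le b\le d\Big\}\subset\R/\Z .
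\]
When $j$ runs through $M$ consecutive integers and $1\le b\le d$, the number $b-jd$ runs through $dM$ consecutive integers. By \eqref{gaps}, the union of the sets $\B_0-j\alpha$ then meets every half-open arc of length $3/(c_0d^2M)$. In particular:
\begin{itemize}
\item[(D)] for any $K^k$ consecutive integers $j$, the union of the sets $\B_0-j\alpha$ meets every half-open arc of length $\eta_k$.
\end{itemize}

\medskip
\noindent{\bf The map $T$.} A right-continuous step function $\varphi:\R/\Z\to\Z$ defines a bijection
\[
Ty=y+\alpha+\varphi(y)\qquad\text{of }\R/m\Z ,
\]
which commutes with $y\mapsto y+1$ and covers the rotation by $\alpha$. Let $\B\subset\R/\Z$ be the union of $\B_0$ and the set of discontinuities of $\varphi$.

Minimal, non-uniquely ergodic two-point extensions of a badly approximable rotation were first found by Chaika \cite{Ch}. We need a version for every $\alpha$ and $m$, so we include a proof.

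\begin{Lemma}\label{lemPhi}
One can choose $\varphi$ so that $T$ is minimal, has exactly $m$ ergodic probability measures, and
\begin{equation}\label{disj}
\B\cap(\B+\alpha)=\emptyset,\qquad0\notin\B\cup(\B+\alpha).
\end{equation}
\end{Lemma}

\begin{proof}
For $m=1$ take $\varphi=0$. Let $m\ge2$. Choose positive integers $Q_i$ whose fractional parts $s_i=\{Q_i\alpha\}$ satisfy $s_{i+1}\le4^{-i}s_i/\max(Q_1,\dots,Q_i)$. Then $\sum_{i<j}Q_is_j<\infty$, and distinct sets of indices give distinct sums of the $s_i$. There are uncountably many such sums. So we can take a sum $a$ over a set of odd indices and a sum $b$ over a set of even indices such that none of $a,b,a+b,a-b$ lies in $\Z+\Z\alpha$.

Consider the $1$-periodic functions
\[
\chi_s(y)=\fl y-\fl{y-s},\qquad\xi_{s,s'}(y)=\chi_s(y)-\chi_s(y-s').
\]
We have $\xi_{s,s'}=\xi_{s',s}$ and $\xi_{s+s'',s'}(y)=\xi_{s,s'}(y)+\xi_{s'',s'}(y-s)$. Hence $\xi_{a,b}$ is the sum, in $L^1(\R/\Z)$, of translates of functions $\xi_{s_i,s_j}$ over distinct pairs $i<j$. For such a pair,
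\[
\xi_{s_i,s_j}=f(\cdot+\alpha)-f,\qquad f=\sum_{l=1}^{Q_i}\chi_{s_j}(\cdot-l\alpha),\qquad\|f\|_1\le Q_is_j .
\]
Summing, $\xi_{a,b}=h_0(\cdot+\alpha)-h_0$ almost everywhere, with $h_0$ measurable, $1$-periodic and integer valued. Put $h(y)=\fl y+h_0(y)$ and
\[
\varphi(y)=\fl{y-a}+\fl{y-b}-\fl{y+\alpha}-\fl{y-a-b}.
\]
Then $\varphi(y)=h(y)-h(y+\alpha)$ almost everywhere, so $h$ modulo $m$ is $T$-invariant. Each of its $m$ level sets projects bijectively onto $\R/\Z$, up to null sets, and so carries an ergodic measure. The average of the $m$ integer translates of any invariant probability measure is normalized Lebesgue measure, because the rotation is uniquely ergodic. So every invariant measure is absolutely continuous, and there are no further ergodic ones.

The map $T$ has no periodic points. Let $U$ be one of the minimal components given by (F1). Its integer translates are components too, and they cover $\R/m\Z$ because the rotation is minimal. Suppose there are $m'$ of them, and let $g$ be the step function with values in $\Z/m'\Z$ that equals $i$ on $U+i$. Then $g(y+1)=g(y)+1$ and $g\circ T=g$, so $\varphi(y)\equiv g(y)-g(y+\alpha)$ modulo $m'$. The jumps of $\varphi$ along any orbit of the rotation therefore add up to $0$ modulo $m'$. But the orbit of $-\alpha$ carries exactly one jump, equal to $-1$. Thus $m'=1$ and $T$ is minimal.

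The four discontinuities of $\varphi$ lie on distinct orbits of the rotation. Replacing $\varphi$ by a translate conjugates $T$ by a rotation, and all but finitely many translates satisfy \eqref{disj}.
\end{proof}

Cut $[0,m)$ at $0$, at $T^{-1}(0)$, and at all points that are congruent modulo $1$ to a point of $\B\cup(\B+\alpha)$. Then $T$ is a translation on each piece. After rescaling $[0,m)$ to $[0,1)$, this is the iet of Theorem~\ref{thmLoc}. We keep working on $[0,m)$.

Given $V$ as in that theorem, let $v(y)=V(i)$ on the $i$-th piece. As a function on $\R/m\Z$, $v$ jumps up by at least $100$ at every cut except $0$, where it jumps down. By (D) the pieces have length at most $\eta_0$, so \eqref{bad} gives
\begin{equation}\label{sep}
|v(T^jx)-v(T^{j'}x)|\ge100\qquad\text{if }0<|j-j'|\le K^3 .
\end{equation}

For $m=1$, the coarser partition that uses only the cuts $0$, $1-\alpha$ and $\B_0$ satisfies Keane's condition. The value $v(y)$ is determined by the pieces of that partition which contain $y$ and $y-\alpha$. This gives the two-letter example mentioned in the introduction.

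\section{Gates and resonances}

Fix $x\in[0,m)$, write $v_j=v(T^jx)$, and let $H$ be the operator with potential $(v_j)$. By a {\it solution} we mean a real sequence $u$, not necessarily in $l^2$, with $Hu=Eu$. The Wronskian $[u,u']=u(j)u'(j+1)-u(j+1)u'(j)$ of two solutions does not depend on $j$. The aim of this section is to show that, on each scale, an energy can resonate in only one place.

\medskip
\noindent{\bf Marks and gates.} The {\it bond} $j$ connects the sites $j$ and $j+1$. A {\it mark} is a pair $r=(j,\sigma)$ formed by a bond and a sign $\sigma=\pm1$. Let $u_r$ be the solution with $u_r(j)=\sigma$ and $u_r(j+1)=1$, and put
\[
Y_r=\sigma\langle e_r,\cdot\rangle e_r,\qquad e_r=\delta_j-\sigma\delta_{j+1}.
\]
Adding $Y_r$ to $H$ removes the bond $j$ and adds $\sigma$ to the potential at its two ends.

The mark $(j,+)$ has {\it level} $k$ if $x+j\alpha+t\in\B$ modulo $1$ for some $t\in(0,\eta_k]$. The mark $(j,-)$ has level $k$ if this holds for some $t\in(-\eta_k,0]$. A mark of level $k$ also has every smaller level.

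A {\it gate} $p=(p^+,p^-)$ consists of a positive and a negative mark, on the same bond or on different bonds. It has level $k$ if both marks do. By (D), any $K^k$ consecutive bonds carry a gate of level $k$. In particular, all gates have level $0$. To a gate we attach the quadratic form
\[
Q_p(u)=[u,u_{p^+}]\,[u,u_{p^-}]\,[u_{p^+},u_{p^-}]
\]
on the space of solutions. If both marks lie on the bond $j$, then $Q_p(u)=2(u(j)^2-u(j+1)^2)$.

We write $p<q$ if the bonds of $p$ are strictly smaller than those of $q$. Such a pair is {\it nested} at $E$ if no nonzero solution satisfies
\[
Q_p(u)\le0\le Q_q(u).
\]

\begin{Lemma}\label{lemRes}
If $p<q$ is not nested at $E$, there are $\tau_r\in[0,1]$, indexed by the four marks of $p$ and $q$, and a vector $w\ne0$ such that $(H+\sum\tau_rY_r)w=Ew$. The vector $w$ is supported on the sites between the first bond of $p$ and the last bond of $q$.
\end{Lemma}

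\begin{proof}
Let $Y$ be a matrix acting on the two sites of the bond $j$. Say that $Y$ {\it joins} a solution $u$ to a solution $\tilde u$ if the sequence $w$, equal to $u$ up to $j$ and to $\tilde u$ from $j+1$ on, satisfies
\[
w(j+1)+(Yw)(j)=u(j+1),\qquad w(j)+(Yw)(j+1)=\tilde u(j).
\]
A sequence made of pieces of solutions, joined in this way at finitely many bonds, solves the perturbed equation. These two identities also show that the sequence is nonzero if one of the solutions is. Direct substitution gives the following, for $r=(j,\sigma)$.
\begin{itemize}
\item[(a)] $Y_r$ joins any two multiples of $u_r$, zero included.
\item[(b)] For $t\ge0$, the matrix $\frac t{1+t}Y_r$ joins $u$ to $u-t\sigma[u,u_r]u_r$.
\item[(c)] The matrix $\tau Y_{(j,+)}+(1-\tau)Y_{(j,-)}$ joins $u$ to $0$ if $u(j+1)=(2\tau-1)u(j)$. It joins $0$ to $u$ if $u(j)=(2\tau-1)u(j+1)$.
\end{itemize}
If the two solutions attached to one of the gates are proportional, then its marks lie on different bonds, and (a) already gives $w$. Assume that this is not the case, and take $u\ne0$ with $Q_p(u)\le0\le Q_q(u)$. It suffices to join $0$ to $u$ across $p$, and $u$ to $0$ across $q$. For a gate on a single bond this is (c).

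Consider a gate whose marks $r,r'$ lie on different bonds, with $r$ to the left. Let $\sigma$ be the sign of $r$ and $W=[u_r,u_{r'}]\ne0$.

If the gate is $q$, then up to a scalar either $u=u_r$, and (a) applies, or $u=u_{r'}-t\sigma Wu_r$ for some real $t$. In the second case $Q_q(u)=tW^4$, so $t\ge0$. Then (b) joins $u$ to $u_{r'}$ at $r$, and (a) joins $u_{r'}$ to $0$ at $r'$.

If the gate is $p$, then up to a scalar either $u=u_{r'}$, and (a) applies, or $u=u_r+t\sigma Wu_{r'}$. In the second case $Q_p(u)=-tW^4$, so $t\ge0$. Then (a) joins $0$ to $u_r$ at $r$, and (b) joins $u_r$ to $u$ at $r'$.
\end{proof}

A pair $p<q$ of gates of level $k$ is {\it $k$-regular} at $E$ if every pair $p'<q'$ of gates of level $k$, lying in the smallest interval of bonds that contains $p$ and $q$, is nested at $E$.

\begin{Proposition}\label{propCount}
Let $p<q<p'<q'$ be gates of level $k$ lying on $K^{k+3}$ consecutive bonds. For every $E$, at least one of the pairs $p<q$ and $p'<q'$ is $k$-regular.
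\end{Proposition}

The idea is that, as the phase increases, eigenvalues move up except when an orbit passes through $0$. Two resonances would make them cross $E$ upwards faster than this single downward jump can compensate.

\begin{proof}
Put $L=K^{k+3}$ and $\eta=\eta_k=c_0/(5L)$. Replacing $x$ by an iterate, assume that the bonds are $0,\dots,L-1$. Suppose the statement fails. Passing to inner pairs, we may assume that neither pair is nested. Lemma~\ref{lemRes} gives two vectors with disjoint supports in $[1,L-1]$, and each vanishes on the bonds of the other pair. So both are eigenvectors of $H+Y$ with eigenvalue $E$, where $Y=\sum\tau_rY_r$ is a sum over eight distinct marks of level $k$.

\smallskip
{\it A monotone family.} Let $\Gamma=(\Z\alpha+\Z)/m\Z$. The element $g=j\alpha+i$ is said to lie in the {\it column} $j=j(g)$; each column has $m$ elements. Let $\HH(t)$ act on $l^2(\Gamma)$ as the adjacency operator of the graph that connects $g$ to $g+\alpha+\varphi(x+t+g)$, plus the potential $v(x+t+g)$. Then $\HH(t)$ is a direct sum of $m$ operators of the form \eqref{ham}. For $t=0$ one of them is $H$, with the site $j$ in the column $j$. For $g\in\Gamma$, the operator $\HH(-g)$ is the translate of $\HH(0)$ by $g$.

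Choose $\delta\in\Gamma\cap(4\eta,5\eta)$. As $t$ increases through $(-\delta,0]$, the operator $\HH(t)$ changes by jumps. By \eqref{disj} they can be sorted into three types, each jump being attached to a column.
\begin{itemize}
\item[(i)] The point $x+t+j\alpha$ reaches $\B$ modulo $1$. The potential increases by at least $100$ on the columns $j$ and $j+1$, and the edges between these columns may be rewired, which is a change of norm at most $2$. The jump is at least $98\,\Pi_j$, where $\Pi_j$ is the projection onto the two columns. We attach it to the column $j$.
\item[(ii)] The point $x+t+g$ reaches $0$ in $\R/m\Z$. The jump has rank one. We attach it to $j(g)$.
\item[(iii)] The point $x+t+g$ reaches $T^{-1}(0)$, and this is not already part of (i). The jump is nonnegative. We attach it to $j(g)$.
\end{itemize}

\smallskip
{\it An intermediate operator.} Let $G=\Gamma\cap[\eta,\delta-\eta]$. The {\it block} of $g\in G$ consists of the columns $j(g),\dots,j(g)+L$. Distinct elements of $G$ lie in distinct columns $j,j'$ with $\|(j-j')\alpha\|<5\eta$. So $|j-j'|>L$ by \eqref{bad}, and the blocks are disjoint.

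Define $X$ by adding to $\HH(-\delta)$, for each $g\in G$,
\begin{itemize}
\item the jumps attached to the block of $g$ that occur at times in $(-\delta,-g]$;
\item the translate $Y^g$ of $Y$ by $g$.
\end{itemize}
On vectors supported in the columns $j(g)+1,\dots,j(g)+L-1$, the operator $X$ acts as $\HH(-g)+Y^g$, which is the translate of $\HH(0)+Y$. Thus each block supports two independent eigenvectors of $X$ with eigenvalue $E$.

A negative mark of $Y^g$ corresponds to a jump of type (i), attached to the same column, at a time in $(-g-\eta,-g]$. This interval lies in $(-\delta,0]$, and that jump has been included in $X$. A positive mark corresponds to a jump of type (i) at a time in $(-g,-g+\eta]\subset(-\delta,0]$, and that jump has not been included. Distinct marks correspond to distinct jumps, and $0\le\sigma Y_r\le2\Pi_j$ for $r=(j,\sigma)$. Therefore each of
\[
X-\HH(-\delta)\qquad\text{and}\qquad\HH(0)-X
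\]
is a nonnegative operator plus a sum of jumps of type (ii). Each jump of type (ii) occurs in exactly one of the two.

\smallskip
{\it Counting.} Compress all operators to the columns $1,\dots,N$. Let $\nu_\le$ and $\nu_<$ count the eigenvalues that are $\le E$ and $<E$. By equidistribution, these columns contain $(\delta-2\eta)N+o(N)$ blocks and $\delta N+o(N)$ jumps of type (ii). The min-max principle gives
\begin{align*}
2(\delta-2\eta)N-o(N)&\le\nu_\le(X)-\nu_<(X)\\
&\le\nu_\le(\HH(-\delta))-\nu_<(\HH(0))+\delta N+o(N).
\end{align*}
Since $\HH(-\delta)$ is a fixed translate of $\HH(0)$, and the eigenvalues of the compressions have multiplicity at most $m$, the difference $\nu_\le(\HH(-\delta))-\nu_<(\HH(0))$ stays bounded as $N\to\infty$. Hence $\delta\le4\eta$, a contradiction.
\end{proof}

\medskip
\noindent{\bf Nested arcs.} Nonzero solutions, up to scalars, are parametrized by
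\[
z(u)=-u(1)/u(0)\in\R\cup\{\infty\}.
\]
If $u(0)=u'(0)=1$, then $[u,u']=z(u)-z(u')$. So, unless $Q_p$ vanishes identically, the set $A(p)=\{Q_p>0\}$ is the open arc that runs in the increasing direction from $z(u_{p^+})$ to $z(u_{p^-})$. A pair $p<q$ is nested exactly when neither form vanishes identically and $\overline{A(q)}\subset A(p)$.

For a nested pair, let $D(p,q)$ be the distance, in the hyperbolic upper half-plane, between the geodesics that span the two arcs. If $p<p'<q$ are successively nested, the middle geodesic separates the other two, so
\begin{equation}\label{super}
D(p,q)\ge D(p,p')+D(p',q).
\end{equation}
If $A(p)=(a,a')$ and $A(q)=(b,b')$ are bounded intervals, the cross-ratio formula
\[
\sinh^2\frac{D(p,q)}2=\frac{(b-a)(a'-b')}{(b'-b)(a'-a)}
\]
gives
\begin{equation}\label{cross}
b'-b\le\sinh^{-2}\big(D(p,q)/2\big)\,\min(b-a,\,a'-b').
\end{equation}

\begin{Lemma}\label{lemGrow}
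If $p<q$ is $k$-regular, and at least $K^{k+1}$ bonds lie strictly between $p$ and $q$, then $D(p,q)\ge(K/4)^{k+1}$.
\end{Lemma}

\begin{proof}
Let $k=0$. Put a single-bond gate on each of $K$ consecutive bonds between $p$ and $q$. Together with $p$ and $q$, these gates are successively nested. In the coordinate $-u(j)/u(j-1)$, the gates on the bonds $j-1$ and $j$ have as arcs the interval $(-1,1)$ and its image under $\zeta\mapsto1/(v_j-E-\zeta)$. If $|v_j-E|\ge50$, their distance is at least $\log49>1$. By \eqref{sep} this fails for at most one of the $K-1$ sites involved. So $D(p,q)\ge K-2\ge K/4$ by \eqref{super}.

Let $k\ge1$. Divide $K^{k+1}$ consecutive bonds between $p$ and $q$ into $K$ runs of length $K^k$, and choose a gate of level $k$ in every second run. This gives gates $p<p_1<\dots<p_{K/2}<q$, successively nested, with at least $K^k$ bonds between $p_i$ and $p_{i+1}$. By Proposition~\ref{propCount} at level $k-1$, two pairs $p_i<p_{i+1}$ that both fail to be $(k-1)$-regular must share a gate. So at most two of the $K/2-1$ pairs fail. By induction and \eqref{super},
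\[
D(p,q)\ge(K/2-3)(K/4)^k\ge(K/4)^{k+1}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thmLoc}}

The theorem will follow from the existence of one eigenvector close to $\delta_0$, with bounds that do not depend on $x$. Put $b(0)=0$ and
\[
b(j)=97^{-|j|}+\sum_{k\ge0:\ |j|\le2K^{k+2}}\sqrt{8\epsilon_k}\qquad(j\ne0).
\]
By \eqref{Klarge}, $\sum_jb(j)<1/8$. If $|j|\le2K^{k+2}$, then $D_k\ge K^{\gamma k}\ge(|j|/2K^2)^\gamma$. It follows that $b(j)\le Ce^{-c|j|^\gamma}$.

\begin{Proposition}\label{propVec}
For every $x$, the operator $H$ has an eigenvector $w$ such that $|w(j)-\delta_0(j)|\le b(j)$ for all $j$.
\end{Proposition}

\begin{proof}
Let $q_0$ be the single-bond gate on the bond $0$. For $k\ge1$ choose a gate $q_k$ of level $k$ on the bonds $K^k<j\le2K^k$. Choose gates $\tilde q_k$ in the same way on the mirror bonds $-j-1$. Put
\[
z_k^\pm(E)=z(u_{q_k^\pm}),\qquad\tilde z_k^\pm(E)=\tilde z(u_{\tilde q_k^\pm}),
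\]
where $\tilde z(u)=-u(-1)/u(0)$, and
\[
F_k^\pm(E)=E-v_0+z_k^\pm(E)+\tilde z_k^\pm(E).
\]
Note that $z_0^\pm=\tilde z_0^\pm=\mp1$.

The reflection $j\mapsto-j$ preserves the signs of the marks and reverses the sign of the forms $Q$. So everything said about $z$ and the arcs $\{Q>0\}$ on the right of the origin holds for $\tilde z$ and the arcs $\{Q<0\}$ on the left. We give the arguments for the right side.

For $k\ge1$, let $j$ be the bond of $q_k^\pm$, and let $B_k^\pm$ be the restriction of $H$ to $[1,j]$ with $\pm1$ added to its last diagonal entry. Then $z_k^\pm(E)$ is finite exactly when $E$ is not an eigenvalue of $B_k^\pm$. In that case the solution $u_{q_k^\pm}$, normalized to be $1$ at the origin, equals $-(B_k^\pm-E)^{-1}\delta_1$ on $[1,j]$, and
\begin{equation}\label{herg}
z_k^\pm(E)=\langle\delta_1,(B_k^\pm-E)^{-1}\delta_1\rangle .
\end{equation}
In particular, $F_k^\pm$ is continuous and strictly increasing on any interval where both $z_k^\pm$ and $\tilde z_k^\pm$ are finite.

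\smallskip
{\it Step 1: the eigenvalue.} Let $(N_k)$ be the following statement about $E$:
\[
-1\le z_k^+<z_{k+1}^+<z_{k+1}^-<z_k^-\le1,\qquad D(q_k,q_{k+1})\ge D_k,
\]
together with its analogue on the left. Define
\[
J_0=[v_0-2,v_0+2],\qquad J_{k+1}=\{E\in J_k:F_{k+1}^+(E)\le0\le F_{k+1}^-(E)\}.
\]
We claim that each $J_k$ is a compact interval, with $F_k^-$ vanishing at its left end and $F_k^+$ at its right end, and that $(N_k)$ and $(N_{k+1})$ hold on $J_k$.

For $E\in J_0$, \eqref{sep} gives $|v_j-E|\ge98$ when $0<|j|\le K^3$. The off-diagonal part of $H$ has norm $2$, and a perturbation as in Lemma~\ref{lemRes} has norm at most $8$. So that lemma cannot produce an eigenvector supported in $[1,2K]$, and the pair $q_0<q_1$ is $0$-regular. Since $A(q_0)=(-1,1)$, Lemma~\ref{lemGrow} gives $(N_0)$ on $J_0$. The statement about the ends of $J_0$ is clear.

Suppose that $J_k$ has the stated form and that $(N_k)$ holds on it. Let $E\in J_k$. Since $F_k^+(E)\le0\le F_k^-(E)$, there are $z\in[z_k^+,z_k^-]$ and $\tilde z\in[\tilde z_k^+,\tilde z_k^-]$ with $E-v_0+z+\tilde z=0$. Hence there is a solution with
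\[
u(-1)=-\tilde z,\qquad u(0)=1,\qquad u(1)=-z .
\]
It satisfies $Q_{\tilde q_k}(u)\le0\le Q_{q_k}(u)$, so the pair $\tilde q_k<q_k$ is not nested. The gates $\tilde q_k<q_k<q_{k+1}<q_{k+2}$ have level $k$ and lie on $K^{k+3}$ consecutive bonds. By Proposition~\ref{propCount}, the pair $q_{k+1}<q_{k+2}$ is $k$-regular. At least $K^{k+1}$ bonds separate its gates, so Lemma~\ref{lemGrow} gives $(N_{k+1})$ on $J_k$.

Also, by $(N_k)$, we have $F_k^+<F_{k+1}^+<F_{k+1}^-<F_k^-$ on $J_k$. So both increasing functions $F_{k+1}^\pm$ are negative at the left end of $J_k$ and positive at its right end. Thus $J_{k+1}$ has the stated form and lies in the interior of $J_k$. The claim follows by induction.

Fix $E_*\in\bigcap_kJ_k$, and put
\[
\mu_k=\min\big(-F_k^+(E_*),F_k^-(E_*)\big)>0,\qquad\Delta_k=F_k^-(E_*)-F_k^+(E_*).
\]
Apply \eqref{cross} on both sides of the origin and add. Since $F_{k+1}^+(E_*)\le0\le F_{k+1}^-(E_*)$, we get
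\begin{equation}\label{Delta}
\mu_{k+1}\le\Delta_{k+1}\le\epsilon_k\min\big(F_{k+1}^+-F_k^+,\,F_k^--F_{k+1}^-\big)(E_*)\le\epsilon_k\mu_k .
\end{equation}
In particular, $\mu_{k+1}\le\mu_k/2$ and $\Delta_k\to0$.

\smallskip
{\it Step 2: the eigenvector.} For $k\ge1$ let $w_k^\pm$ be the vector that equals $1$ at the origin, equals $-(B_k^\pm-E_*)^{-1}\delta_1$ on the right, is defined in the same way on the left, and is zero elsewhere. It is supported in $[-2K^k,2K^k]$. By \eqref{herg},
\begin{equation}\label{poles}
F_k^\pm(E)=E-v_0+\sum_i\frac{c_i}{t_i-E},\qquad(F_k^\pm)'(E_*)=\|w_k^\pm\|^2,
\end{equation}
with $c_i\ge0$ and $t_i\notin J_{k-1}$.

For the solution $u_{q_1^\pm}$, the ratio $\zeta_j=-u(j+1)/u(j)$ has modulus one on the bond of $q_1^\pm$, and $\zeta_{j-1}=1/(v_j-E_*-\zeta_j)$. Hence $|\zeta_j|\le1/97$ on the earlier bonds $j\ge0$, and
\begin{equation}\label{w1}
|w_1^\pm(j)|\le97^{-|j|}.
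\end{equation}
We prove by induction on $k\ge0$ that
\begin{align}
&[E_*-\mu_k/4,\,E_*+\mu_k/4]\subset J_k,\label{radius}\\
&\|w_{k+2}^\pm-w_{k+1}^\pm\|^2\le8\epsilon_k.\label{cauchy}
\end{align}

For $k=0$, \eqref{radius} holds because $\mu_0=2-|E_*-v_0|$. Let $k\ge1$. By \eqref{w1}, \eqref{Klarge} and the earlier cases of \eqref{cauchy}, $\|w_k^\pm\|^2\le2$. Let $|E-E_*|\le\mu_k/4\le\mu_{k-1}/8$. By \eqref{radius} for $k-1$, we have $E\in J_{k-1}$ and $(t_i-E)/(t_i-E_*)\ge1/2$ for all $i$. So \eqref{poles} gives
\[
|F_k^\pm(E)-F_k^\pm(E_*)|\le2\|w_k^\pm\|^2\,|E-E_*|\le\mu_k .
\]
Thus $E\in J_k$, which proves \eqref{radius}.

Now let $k\ge0$ and assume \eqref{radius}. Put $A=B_{k+2}^\pm$ and $A'=A+Y_r$, where $r=q_{k+1}^\pm$. Then $A'$ is the direct sum of $B_{k+1}^\pm$ and the block between the marks $q_{k+1}^\pm$ and $q_{k+2}^\pm$. The eigenvalues of that block are the energies at which $z_{k+1}^\pm=z_{k+2}^\pm$. By $(N_{k+1})$, these two numbers are finite and distinct throughout $J_k$. So neither $A$ nor $A'$ has an eigenvalue in $J_k$. By \eqref{radius}, the symmetric rank one matrix
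\[
R=(A-E_*)^{-1}-(A'-E_*)^{-1}
\]
has norm at most $8/\mu_k$. Because it has rank one,
\[
\|R\delta_1\|^2=\|R\|\,|\langle\delta_1,R\delta_1\rangle|\le\frac8{\mu_k}|z_{k+2}^\pm-z_{k+1}^\pm|\le\frac8{\mu_k}(z_{k+1}^--z_{k+1}^+),
\]
all evaluated at $E_*$. The vector $R\delta_1$ is the part of $w_{k+1}^\pm-w_{k+2}^\pm$ to the right of the origin. Adding the estimate for the left side and using \eqref{Delta}, we obtain
\[
\|w_{k+2}^\pm-w_{k+1}^\pm\|^2\le8\Delta_{k+1}/\mu_k\le8\epsilon_k .
\]
This proves \eqref{cauchy} and completes the induction.

Hence $w_k^+$ converges in $l^2$ to a vector $w$ with $w(0)=1$. The vector $(H-E_*)w_k^+$ vanishes for $0<|j|<K^k$, and at the origin it equals $-F_k^+(E_*)$, which tends to zero. So $Hw=E_*w$. The bound on $w$ follows from \eqref{w1}, \eqref{cauchy} and the supports of the $w_k^+$.
\end{proof}

We can now finish the proof of Theorem~\ref{thmLoc}. Applying Proposition~\ref{propVec} to $T^lx$, we find for each $l\in\Z$ an eigenvector $w^{(l)}$ of $H$ with
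\begin{equation}\label{close}
|w^{(l)}(j)-\delta_l(j)|\le b(j-l),\qquad j\in\Z .
\end{equation}
Every $\omega\in\Omega_\lambda$ is a pointwise limit of itineraries. The eigenvalues are bounded and \eqref{close} is uniform in $x$. Passing to subsequences, we see that $H_{V(\omega)}$ also has eigenvectors satisfying \eqref{close}.

Let $U$ be the operator with $U\delta_l=w^{(l)}$. By Schur's test, $\|U-I\|\le\sum_jb(j)<1$, so $U$ is invertible. Thus the vectors $w^{(l)}$ are linearly independent and span a dense subspace. The eigenvalues of \eqref{ham} are simple, so these vectors are orthogonal. Their norms are at least $1$, and normalizing them gives the required basis. The remaining assertions of the theorem are contained in Lemma~\ref{lemPhi}. \qed

\begin{proof}[Proof of Corollary~\ref{corRot}]
The first half is Theorem~\ref{thmLoc} with $m=1$. If $\alpha$ is not badly approximable, choose $q_i\to\infty$ with $\sum q_i\|q_i\alpha\|<\infty$. If $f$ has $n$ discontinuities, the condition of Theorem~\ref{thmDP} fails for $q=q_i$ on a set of $x$ of measure at most $2nq_i\|q_i\alpha\|$. The Borel--Cantelli lemma finishes the proof.
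\end{proof}

\begin{proof}[Proof of Corollary~\ref{corSub}]
Take $m=1$ and $\alpha=(\sqrt5-1)/2$. By Theorems~\ref{thmZero} and~\ref{thmLoc}, it suffices to show that the forward itinerary of $0$ is a letter-to-letter image of a fixed point of a primitive substitution. Durand \cite{Du} proved that a uniformly recurrent sequence has this property exactly when it has finitely many derived sequences. These are its codings by the return words to its prefixes. We check this by the argument of Boshernitzan and Carroll \cite{BC}. Below, $C$ denotes constants that do not depend on the prefix.

The prefix of length $\ell$ corresponds to an interval $[0,t)$. By \eqref{gaps}, both $\ell$ and the return times to $[0,t)$ are at most $C/t$. The derived sequence is the itinerary of $0$ under the first return map, for the partition of $[0,t)$ by return words. The endpoints of that partition, including $t$, and the displacements of the return map are numbers
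\[
\frac{a+b\alpha}{2d},\qquad a,b\in\Z,\quad|b|\le C/t,
\]
of modulus at most $t$. So their Galois conjugates have modulus at most $C/t$.

Multiply these numbers by a power of the unit $\alpha^{-1}$ comparable to $1/t$. They become elements of $(2d)^{-1}\Z[\alpha]$ that are bounded by a constant, together with their conjugates. There are finitely many such elements. So there are finitely many rescaled return maps and partitions, and hence finitely many derived sequences.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADZ} A. Avila, D. Damanik, Z. Zhang, Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 330 (2014), 469--498.

\bibitem{Bo} M. Boshernitzan, A unique ergodicity of minimal symbolic flows with linear block growth, J. Analyse Math. 44 (1984/85), 77--96.

\bibitem{BC} M. Boshernitzan, C. R. Carroll, An extension of Lagrange's theorem to interval exchange transformations over quadratic fields, J. Anal. Math. 72 (1997), 21--44.

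\bibitem{Ch} J. Chaika, Skew products over rotations with exotic properties, arXiv:1105.3632.

\bibitem{CDK} J. Chaika, D. Damanik, H. Kr\"uger, Schr\"odinger operators defined by interval exchange transformations, J. Mod. Dyn. 3 (2009), 253--270.

\bibitem{CGO} M. Cobo, C. Gutierrez, C. R. de Oliveira, Cantor singular continuous spectrum for operators along interval exchange transformations, arXiv:0705.2512.

\bibitem{DKL} D. Damanik, R. Killip, D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, Comm. Math. Phys. 212 (2000), 191--204.

\bibitem{DL} D. Damanik, D. Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, Duke Math. J. 133 (2006), 95--123.

\bibitem{DP} F. Delyon, D. Petritis, Absence of localization in a class of Schr\"odinger operators with quasiperiodic potential, Comm. Math. Phys. 103 (1986), 441--444.

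\bibitem{Du} F. Durand, A characterization of substitutive sequences using return words, Discrete Math. 179 (1998), 89--101.

\bibitem{EG} B. Eichinger, P. Gohlke, Spectral properties of Schr\"odinger operators associated to almost minimal substitution systems, arXiv:2002.04552.

\bibitem{HP} L. Hetzel, R. Pavlov, Periodic structure and Schr\"odinger operators for codings of circle rotations, arXiv:2609.00301.

\bibitem{JK} S. Jitomirskaya, I. Kachkovskiy, All couplings localization for quasiperiodic operators with monotone potentials, J. Eur. Math. Soc. 21 (2019), 777--795.

\bibitem{Jo} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, J. Differential Equations 61 (1986), 54--78.

\bibitem{KKPS} I. Kachkovskiy, S. Krymski, L. Parnovski, R. Shterenberg, Perturbative diagonalization for Maryland-type quasiperiodic operators with flat pieces, J. Math. Phys. 62 (2021).

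\bibitem{KH} A. Katok, B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge University Press, 1995.

\bibitem{Ke} M. Keane, Interval exchange transformations, Math. Z. 141 (1975), 25--31.

\bibitem{Ko} S. Kotani, Jacobi matrices with random potentials taking finitely many values, Rev. Math. Phys. 1 (1989), 129--133.

\bibitem{LQ} Q.-H. Liu, Y.-H. Qu, Uniform convergence of Schr\"odinger cocycles over simple Toeplitz subshift, Ann. Henri Poincar\'e 12 (2011), 153--172.

\bibitem{Pa} L. Pastur, Spectral properties of disordered systems in the one-body approximation, Comm. Math. Phys. 75 (1980), 179--196.

\bibitem{Zh} Z. Zhang, On the spectrums of ergodic Schr\"odinger operators with finitely valued potentials, arXiv:1502.02317.

\end{thebibliography}

\end{document}
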